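# Robust matrix completion at the information-theoretic limits

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that principal component pursuit exactly recovers a $\mu$-incoherent $n\times n$ matrix of rank $r$ from $O(\mu rn\log n)$ random entries, even if an adversary who has seen the sample corrupts a fraction $c/(\mu r)$ of the observations in every row and column. Both orders are optimal. At the same sample size, we give a polynomial-time algorithm whose Frobenius error under arbitrary additional noise is at most an absolute constant times the noise level. This closes a gap pointed out by Kelner, Li, Liu, Sidford and Tian, whose bound loses a factor $r^{1.5+o(1)}$. Neither result depends on the condition number.

## 1. Problem and results

Throughout, $L=U\Sigma V^\top$ is the compact SVD of a fixed real $n_1\times n_2$ matrix of rank $r\ge1$, and $n=n_1+n_2$. We write $A_i$ for the $i$th row of $A$ and $|\cdot|$ for the Euclidean norm. Our only assumption on $L$ is standard incoherence:
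$$|U_i|^2\le \nu_1:=\frac{\mu r}{n_1},\qquad |V_j|^2\le\nu_2:=\frac{\mu r}{n_2}.$$
Put $\nu=\max(\nu_1,\nu_2)$ and $\bar\nu=\sqrt{\nu_1\nu_2}$.

The norms $\|\cdot\|$, $\|\cdot\|_*$ and $\|\cdot\|_F$ are the spectral, nuclear and Frobenius norms. The norms $\|\cdot\|_1$ and $\|\cdot\|_\infty$ are entrywise. For a set $\Gamma$ of positions, $Z_\Gamma$ equals $Z$ on $\Gamma$ and zero elsewhere.

The sample $\Omega$ contains each position independently with probability $p$. A set of positions is **$\alpha$-sparse** if it has at most $\alpha pn_2$ elements in each row and at most $\alpha pn_1$ in each column. We assume
$$p\ge C_0\,\nu\log n,\qquad 0\le\alpha\le \frac{c_0}{\mu r},\tag{1}$$
where $c_0$ is a small absolute constant and $C_0$ is a large one, chosen after $c_0$. Since $p\le1$ and $\nu\ge 1/n$, this forces $n\ge10$.

### 1.1 Previous results

In this subsection $n_1=n_2$, and $\kappa$ is the condition number of $L$.

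**Missing entries only.** Candès and Tao [2] showed that order $\mu rn\log n$ samples are necessary. Ding and Chen [3] came within a factor $\log(2\mu r)$. Hariri [4] and Yan et al. [5] recently attained the optimal order for uncorrupted observations.

**Outliers only.** Principal component pursuit was introduced in [6, 7]. With all entries observed, it tolerates a fraction $c/(\mu r)$ of arbitrary outliers in each row and column [8].

**Both together.** Under standard incoherence, the best guarantees I know are at least quadratic in the rank.

| Source | Samples | Outlier fraction |
|---|---|---|
| Yi et al. [9] | $\mathrm{poly}(\kappa)\,\mu^2r^2n\log n$ | $1/(\mathrm{poly}(\kappa)\,\mu r^{3/2})$ |
| Cherapanamjeri, Gupta, Jain [10] | $\mu^2r^2n$ times logarithms of $n$ and the accuracy | $c/(\mu r)$, fixed before sampling |
| Chen, Fan, Ma, Yan [11] | $\kappa^4\mu^2r^2n\,\mathrm{polylog}\,n$ | random locations and signs |
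| Wang, Wei [12] | $\kappa^4\mu^3r^3n\log n$ | $c/(\kappa\mu r)^2$ |
| **This paper** | $\mu rn\log n$ | $c/(\mu r)$, chosen after sampling |

The bounds $\mu rn\,\mathrm{polylog}\,n$ in [13, 14] also assume joint incoherence, a bound on $\|UV^\top\|_\infty$ that can cost another factor $\mu r$. They permit a constant fraction of *randomly located* outliers, a regime that our results do not cover.

**Dense noise.** Suppose entries of $L+N$ are observed, with $\|N\|_F\le\Delta$. The error bound of Candès and Plan [15] is of order $\sqrt n\,\Delta$. Krahmer and Stöger [16] showed that constrained nuclear norm minimization can suffer a dimension-dependent loss. Kelner et al. [17] obtained error $r^{1.5+o(1)}\Delta$ from $\tilde O(nr^{2+o(1)})$ samples when $\mu=\tilde O(1)$. They noted that they knew no information-theoretic barrier to error $O(\Delta)$.

For Gaussian noise of variance $s^2$, the oracle error is $s\sqrt{rn/p}$ [15]. Chen et al. [18] attain it up to factors of $\kappa$, using $\kappa^4\mu^2r^2n\log^3n$ samples and an upper bound on $s$.

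### 1.2 New results

**Theorem 1 (exact recovery).** Assume (1), and let $\lambda=C_1\bar\nu/p$ for a suitable absolute constant $C_1$. With probability at least $1-n^{-10}$, the following holds simultaneously for every $\alpha$-sparse set $\Gamma$, every set $O\supseteq\Omega\setminus\Gamma$, and every matrix $M$ that agrees with $L$ on $O\setminus\Gamma$. The unique minimizer of
$$\|X\|_*+\lambda\|(M-X)_O\|_1\tag{2}$$
is $X=L$.

Thus the adversary may inspect $L$ and $\Omega$, alter or delete the entries in $\Gamma$, and reveal any further correct entries.

**Theorem 2 (stable recovery).** Assume (1). There is an algorithm that takes $\Omega,M,p,\mu,r,\alpha$ and $\eta>0$, runs in time polynomial in the input size and $\log(1/\eta)$, and has the following property with probability at least $1-n^{-10}$.

For all $S^\star,E,F$ supported on $\Omega$, with the support of $S^\star$ being $\alpha$-sparse, its output $\hat X$ on input $M=L_\Omega+S^\star+E+F$ satisfies
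$$\|\hat X-L\|_F\le C(\varepsilon+\eta),\qquad 
\varepsilon:=\frac{\|E\|_F}{\sqrt p}+\frac{\sqrt r\,\|F\|}{p}+\sqrt{\alpha n_1n_2}\,\|F\|_\infty .$$
Here $C$ is absolute, and the algorithm does not need to know $\varepsilon$.

**Corollary 3.** Let $p\ge C_0\nu\log n$ and $M=(L+N)_\Omega$. Each of the following is achieved in polynomial time with probability at least $1-3n^{-10}$.

- (a) If $N$ is any fixed matrix with $\|N\|_F\le\Delta$, then $\|\hat X-L\|_F\le C(\Delta+\eta)$.
- (b) If $N$ has independent $\mathcal N(0,s^2)$ entries, independent of $\Omega$, then $\|\hat X-L\|_F\le C(s\sqrt{rn/p}+\eta)$, for every $s$.

Section 6 shows that both conditions in (1), and the error in (a), are optimal up to constants. The algorithms solve semidefinite programs, so they are slower than the nearly linear time method of [17]. Constants are not optimized.

### 1.3 Ideas and credit

Two ideas in our proofs have parallels in the work of Qiu and Vaswani [1] on recursive sparse recovery.

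The first is that a sparse error interacts weakly with an incoherent subspace, so repeated correction contracts. The second resembles their cluster-PCA. When magnitudes vary widely, one groups them into clusters of comparable size and treats each cluster given the larger ones. Each cluster is charged by its own size, so the total cost does not depend on the range of magnitudes.

We cluster the *rows and columns of the error matrix*, where they cluster eigenvalues. Our clustering yields one sampling inequality, Proposition 5, that is uniform over errors with arbitrarily uneven rows and columns. Given that inequality, both theorems are deterministic. This is why the adversary may see the sample.

Several ingredients have known origins:

- Lemma 4 is an online compression argument, in the spirit of the recent work of Burstein, Iosevich and Krause on bounded orthonormal systems [19].
- The use of level sets follows Bourgain and Haviv–Regev [20].
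- The log-determinant potential comes from Christiano's work on online learning [21].
- Section 4 uses Gross's golfing scheme [22] with row and column norms as in Chen [23], but reuses one sample in every round.
- Section 5 uses perspective relaxations of rank and sparsity; see [24].

## 2. A compression lemma

**Lemma 4.** Let $\mathcal C$ be a nonempty compact convex set in a finite-dimensional space, and let $\Phi:\mathcal C\to[-1,1]^D$ be linear. Let $\Psi:\mathcal C\to\mathbb R$ be continuous, with $\max\Psi-\min\Psi\le B$ and
$$\Psi\Big(\frac{a+b}2\Big)\le\frac{\Psi(a)+\Psi(b)}2-\frac18\|\Phi a-\Phi b\|_\infty^2\qquad(a,b\in\mathcal C).\tag{3}$$
Then there are sets $\{0\}=\mathcal N_0\subseteq\mathcal N_1\subseteq\cdots\subseteq\mathbb R^D$, with $|\mathcal N_t|\le(2D+1)^t$, that have the following property. For every $f\in\Phi(\mathcal C)$, the function $\tau_f(\theta)=\min\{t:\operatorname{dist}_\infty(f,\mathcal N_t)\le\theta\}$ satisfies
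$$\int_0^\infty\tau_f(\theta)\,2\theta\,d\theta\le16B+2 .$$

*Proof.* Use an alphabet of $2D+1$ letters: "halve", and the pairs $(z,\pm)$ with $1\le z\le D$. A word determines a state $(\mathcal C',\gamma)$, starting from $(\mathcal C,1/2)$. Let $c$ minimize $\Psi$ on the current set $\mathcal C'$, with ties broken by a fixed rule.

- The letter "halve" replaces $\gamma$ by $\gamma/2$.
- The letter $(z,\pm)$ replaces $\mathcal C'$ by $\{b\in\mathcal C':\pm(\Phi b-\Phi c)_z\ge\gamma\}$. Call this a cut.

Discard words that lead to the empty set. The output of a word is $\Phi c$ for its final state. Let $\mathcal N_t$ consist of $0$ and the outputs of all words of length less than $t$. Then $|\mathcal N_t|\le(2D+1)^t$.

Given $f=\Phi c^\star$, build an infinite word as follows. Let $(\mathcal C_t,\gamma_t)$ and $c_t$ be the state and minimizer after $t$ letters. If $\|f-\Phi c_t\|_\infty\le\gamma_t$, halve. Otherwise cut at a coordinate where $|f-\Phi c_t|$ exceeds $\gamma_t$, using the sign of that difference. Then $c^\star\in\mathcal C_t$ for all $t$.

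At a cut, the midpoint of $c_t$ and $c_{t+1}$ lies in $\mathcal C_t$. Minimality of $c_t$ and (3) give $\Psi(c_{t+1})-\Psi(c_t)\ge\gamma_t^2/4$. So cuts contribute at most $4B$ to $\sum_t\gamma_t^2$. Halvings contribute at most $1/3$.

We have $\operatorname{dist}_\infty(f,\mathcal N_t)\le2\gamma_t$. To see this, use the output at the last halving before time $t$, or $0$ if there was none. Since the sets $\mathcal N_t$ are nested,
$$\int_0^\infty\tau_f(\theta)\,2\theta\,d\theta=\sum_{t\ge0}\operatorname{dist}_\infty(f,\mathcal N_t)^2\le16B+\tfrac43.\qquad\blacksquare$$

Call this integral the *cost* of $f$. We need two instances.

**Linear forms.** Fix vectors $v_j$ with $|v_j|\le1$. Take $\mathcal C$ to be the unit ball, $\Phi a=(\langle a,v_j\rangle)_j$ and $\Psi(a)=|a|^2/2$. The cost is at most $10$.

**Unit Gram matrices.** A *unit Gram matrix* has entries $\langle x_i,y_j\rangle$ with $|x_i|,|y_j|\le1$, in any dimension. Let $J$ be the disjoint union of its row and column index sets. Take
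$$\mathcal C=\{G\in\mathbb R^{J\times J}:G\succeq0,\ G_{kk}\le1\},\qquad\Psi(G)=-4\log\det(I+G),$$
and let $\Phi$ extract the row-by-column block. Since $0\le\log\det(I+G)\le\operatorname{tr}G$, we may take $B=4|J|$.

Put $A=I+G$. For every $i,j$, the second derivative of $\Psi$ in a symmetric direction $Z$ is
$$4\|A^{-1/2}ZA^{-1/2}\|_F^2\ \ge\ \frac{4Z_{ij}^2}{A_{ii}A_{jj}}\ \ge\ Z_{ij}^2 .$$
The first inequality follows from $Z_{ij}=(A^{1/2}e_i)^\top(A^{-1/2}ZA^{-1/2})(A^{1/2}e_j)$. Hence (3) holds, and the cost is at most $66|J|$.

## 3. The sampling inequality

Call the $n$ rows and columns *lines*. In this section and in all weights below, $i$ denotes a row, $j$ a column and $k$ any line. Put $u_i=U_i/\sqrt{\nu_1}$ and $v_j=V_j/\sqrt{\nu_2}$. These are fixed vectors of norm at most one.

A *weight system* assigns to each line an integer power of two, $\sigma_k$, with $\max\sigma\le2^n\min\sigma$. Write $m_{ij}=\max(\sigma_i,\sigma_j)$. A matrix $f$ is *$\sigma$-admissible* if, for some $\chi\in\{0,1\}$,
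$$f_{ij}=\min(\sigma_i,\sigma_j)\,g_{ij}
+\sigma_i\Big(\frac{\sigma_i}{m_{ij}}\Big)^{\chi}\langle a_i,v_j\rangle
+\sigma_j\Big(\frac{\sigma_j}{m_{ij}}\Big)^{\chi}\langle u_i,b_j\rangle .\tag{4}$$
Here $|a_i|,|b_j|\le1$, and there are unit Gram matrices $G^1,G^2$ such that $g_{ij}=G^1_{ij}$ when $\sigma_j\le\sigma_i$ and $g_{ij}=G^2_{ij}$ otherwise. Note that $|f_{ij}|\le3m_{ij}$.

**Proposition 5.** Let $K=10^6$. With probability at least $1-n^{-10}$, every weight system $\sigma$ and every $\sigma$-admissible $f$ satisfy
$$\|f\|_F^2\le\frac Kp\Big(\|f_\Omega\|_F^2+\log n\sum_k\sigma_k^2\Big).\tag{5}$$

*Proof.* By homogeneity we may assume $\sigma_k\in\{1,2^{-1},\dots,2^{-n}\}$.

*Step 1: clusters and pieces.* Associate with $f$ the following pieces, each with a scale:

- for each row $i$, the vector $(\langle a_i,v_j\rangle)_j$, with scale $\sigma_i$;
- for each column $j$, the vector $(\langle u_i,b_j\rangle)_i$, with scale $\sigma_j$;
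- for each value $s$ taken by the weights, the restrictions of $G^1$ and $G^2$ to the lines in $J_s=\{k:\sigma_k\ge s\}$, with scale $s$. Empty restrictions are omitted.

Each piece is an instance of Lemma 4. Its sets $\mathcal N_t$ depend only on the fixed vectors $u_i,v_j$, or only on $J_s$.

For $\theta>0$, call a line *heavy* if $\sigma_k>\theta$. Let $h(\theta)$ be the number of heavy lines, and put
$$\ell(\theta)=h(\theta)+\sum_{\text{pieces }\pi\text{ of scale }s>\theta}\tau_\pi(\theta/s).$$
Since the weights are powers of two, $\sum_s s^2|J_s|\le\frac43\sum_k\sigma_k^2$. The two cost bounds therefore give
$$\int_0^\infty\ell(\theta)\,2\theta\,d\theta\le11\sum_k\sigma_k^2+132\sum_ss^2|J_s|\le187\sum_k\sigma_k^2.\tag{6}$$

*Step 2: a short description at each accuracy.* Given $\theta$, record $\chi$ and the list of heavy lines with their weights. This list determines $J_s$ for every $s>\theta$. For each piece $\pi$ of scale $s>\theta$, record an element of $\mathcal N_{\tau_\pi(\theta/s)}$ that is within $\theta/s$ of the piece.

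From this record, form a matrix $\tilde f$ by substituting the approximations into (4). Keep the first term only if both $i$ and $j$ are heavy, the second only if $i$ is heavy, and the third only if $j$ is heavy. The record determines every coefficient needed, because it determines $m_{ij}$ whenever one of the two lines is heavy.

Each retained term has error at most $\theta$. Each dropped term has absolute value at most $\theta$. Hence $\|f-\tilde f\|_\infty\le3\theta$, and the set $A_\theta=\{|\tilde f|>4\theta\}$ satisfies
$$\{|f|>7\theta\}\subseteq A_\theta\subseteq\{|f|>\theta\}.\tag{7}$$

If $\ell(\theta)=0$, then $\tilde f=0$ and $A_\theta$ is empty. Otherwise write the record using:

- one symbol for $\chi$;
- one symbol for each heavy line with its weight;
- one separator for each of the at most $3h(\theta)$ recorded pieces;
- $t$ symbols for an element of $\mathcal N_t$.

This takes at most $5\ell(\theta)$ symbols from an alphabet of size at most $n^3$, including a padding symbol. So, over all $\sigma$, $f$ and $\theta$ with $\ell(\theta)=\ell\ge1$, there are at most $n^{15\ell}$ possible matrices $\tilde f$. Each $|\tilde f|$ has at most $n^2$ superlevel sets. Thus $A_\theta$ belongs to a deterministic family $\mathcal F_\ell$ of at most $n^{17\ell}$ sets.

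*Step 3: union bound.* For a fixed set $A$ we have $\mathbb Ee^{-|A\cap\Omega|}\le e^{-p|A|/2}$. By Markov's inequality,
$$\mathbb P\big(p|A|/2>|A\cap\Omega|+x\big)\le e^{-x}.$$
Take $x=28\ell\log n$ for $A\in\mathcal F_\ell$. The total failure probability is at most $\sum_{\ell\ge1}n^{-11\ell}\le n^{-10}$. Outside this failure event, (7) gives, for all $\sigma$, $f$ and $\theta$,
$$\frac p2\,\#\{|f|>7\theta\}\le\#\{|f_\Omega|>\theta\}+28\,\ell(\theta)\log n .$$
Integrate against $2\theta\,d\theta$ and use (6):
$$\frac p{98}\|f\|_F^2\le\|f_\Omega\|_F^2+28\cdot187\,\log n\sum_k\sigma_k^2 .$$
This implies (5). $\blacksquare$

In Sections 4 and 5 we fix an $\Omega$ for which (5) holds.

## 4. Proof of Theorem 1

Let $\Pi_U=I-UU^\top$ and $\Pi_V=I-VV^\top$. Write $Z_\perp=\Pi_UZ\Pi_V$ and $Z_T=Z-Z_\perp$. Thus $Z_T$ is the orthogonal projection of $Z$ onto the tangent space $T=\{Z:Z_\perp=0\}$. Define two norms:
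$$\|Z\|_\flat=\max\Big\{\max_i\frac{|Z_i|}{\sqrt{\nu_1}},\ \max_j\frac{|(Z^\top)_j|}{\sqrt{\nu_2}}\Big\},$$
$$\|Z\|_\sharp=\max\Big\{\|Z\|,\ \max_i\frac{|(ZV)_i|}{\sqrt{\nu_1}},\ \max_j\frac{|(Z^\top U)_j|}{\sqrt{\nu_2}}\Big\}.$$
The identity $Z_T=ZVV^\top+UU^\top Z\Pi_V$ and its transposed analogue give
$$\|Z_T\|_\flat\le2\|Z\|_\sharp .\tag{8}$$
If $\Gamma$ is $\alpha$-sparse, then
$$\|Z_\Gamma\|_\sharp\le d\,\|Z\|_\infty,\qquad d:=\alpha p\sqrt{n_1n_2}.\tag{9}$$
For the spectral norm this is the Schur test. For rows, $|(Z_\Gamma V)_i|\le\alpha pn_2\sqrt{\nu_2}\,\|Z\|_\infty=d\sqrt{\nu_1}\,\|Z\|_\infty$. Columns are symmetric.

Set $\lambda_0=576K\bar\nu/p$ and $\lambda=4\lambda_0$. For $c_0$ small enough,
$$d\lambda_0=576K\alpha\mu r\le1/32.\tag{10}$$

**Lemma 6.** For every $W$ with $\|W\|_\flat\le1$, there is a $Y$ supported on $\Omega$ with $\|Y\|_\infty\le\lambda_0$ and $\|W-Y\|_\sharp\le1/32$.

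*Proof.* We have $\|Z\|_\sharp=\max_{H\in\mathcal B}\langle Z,H\rangle$, where $\mathcal B$ is the compact convex set of matrices
$$H=H_0+\nu_1^{-1/2}AV^\top+\nu_2^{-1/2}UB^\top,\qquad\|H_0\|_*+\sum_i|A_i|+\sum_j|B_j|\le1.$$
By the minimax theorem, it suffices to show that every $H\in\mathcal B$ satisfies
$$\langle W,H\rangle\le\lambda_0\|H_\Omega\|_1+1/32.\tag{11}$$

Using the SVD, write $(H_0)_{ij}=\langle x_i,y_j\rangle$ with $\sum|x_i|^2=\sum|y_j|^2=\|H_0\|_*$. Put
$$q_i=|x_i|^2+|A_i|+\tfrac1n,\qquad q_j=|y_j|^2+|B_j|+\tfrac1n,\qquad\rho=\sqrt{\nu_2/\nu_1}.$$
Then $\sum_kq_k\le3$. Choose powers of two with
$$\sigma_i^2\in[\rho q_i,\,4\rho q_i),\qquad\sigma_j^2\in[q_j/\rho,\,4q_j/\rho).$$
The ratio of any two weights is at most $4n$, so $\sigma$ is a weight system. Moreover,
$$\nu_1\sum_i\sigma_i^2+\nu_2\sum_j\sigma_j^2\le12\bar\nu,\qquad\sum_k\sigma_k^2\le12\nu/\bar\nu.\tag{12}$$

We can write
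$$H_{ij}=\sigma_i\sigma_j\Big\langle\frac{\sqrt\rho\,x_i}{\sigma_i},\frac{y_j}{\sqrt\rho\,\sigma_j}\Big\rangle+\sigma_i^2\Big\langle\frac{\rho A_i}{\sigma_i^2},v_j\Big\rangle+\sigma_j^2\Big\langle u_i,\frac{B_j}{\rho\sigma_j^2}\Big\rangle,$$
and every vector displayed has norm at most one. So $f_{ij}=H_{ij}/m_{ij}$ is admissible with $\chi=1$. Also $f_{ij}^2\le3m_{ij}|f_{ij}|=3|H_{ij}|$.

Since $m_{ij}^2\le\sigma_i^2+\sigma_j^2$, (12) gives $\sum W_{ij}^2m_{ij}^2\le12\bar\nu$. Put $z=\bar\nu\|H_\Omega\|_1/p$. By Cauchy–Schwarz, (5) and (12),
$$\langle W,H\rangle^2\le12\bar\nu\,\|f\|_F^2\le36Kz+144K\,\frac{\nu\log n}p .$$
Hence $\langle W,H\rangle\le6\sqrt{Kz}+12\sqrt{K/C_0}$. The first term is at most $576Kz+1/64$. The second is at most $1/64$ for $C_0$ large. This proves (11). $\blacksquare$

**Lemma 7.** For every $\alpha$-sparse $\Gamma$, every $W\in T$ and every $H$,
$$|\langle W,H\rangle|\le\|W\|_\flat\Big(\tfrac87\lambda_0\|H_{\Omega\setminus\Gamma}\|_1+\tfrac1{14}\|H_\perp\|_*\Big).$$

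*Proof.* Assume $\|W\|_\flat=1$, and put $W^0=W$. Suppose $W^t\in T$ satisfies $\|W^t\|_\flat\le8^{-t}$. Apply Lemma 6 to $8^tW^t$, rescale, and delete the entries in $\Gamma$. By (9) and (10), this gives a matrix $Y^t$ supported on $\Omega\setminus\Gamma$ with
$$\|Y^t\|_\infty\le8^{-t}\lambda_0,\qquad\|W^t-Y^t\|_\sharp\le8^{-t}/16.$$
Put $W^{t+1}=(W^t-Y^t)_T$. By (8), $\|W^{t+1}\|_\flat\le8^{-t-1}$, so the construction continues.

Let $Y=\sum_{t\ge0}Y^t$. Then $\|Y\|_\infty\le\frac87\lambda_0$, and $Y_T=W$ by telescoping. Since $Y^t_\perp=(Y^t-W^t)_\perp$, we also have $\|Y_\perp\|\le\frac87\cdot\frac1{16}=\frac1{14}$. The lemma follows from
$$\langle W,H\rangle=\langle Y,H_{\Omega\setminus\Gamma}\rangle-\langle Y_\perp,H_\perp\rangle.\qquad\blacksquare$$

*Proof of Theorem 1.* Let $X=L+H$, and put
$$Q=\lambda\operatorname{sign}(H_\Gamma),\qquad W=UV^\top-Q_T.$$
By (9) and (10), $\|Q\|_\sharp\le1/8$. By (8), $\|W\|_\flat\le5/4$.

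The subgradient inequality for the nuclear norm gives
$$\|L+H\|_*-\|L\|_*\ge\langle UV^\top,H\rangle+\|H_\perp\|_* .$$
The second term of (2) changes by at least $\lambda\|H_{\Omega\setminus\Gamma}\|_1-\langle Q,H\rangle$. So the objective at $X$ exceeds the objective at $L$ by at least
$$\langle W,H\rangle+\tfrac78\|H_\perp\|_*+4\lambda_0\|H_{\Omega\setminus\Gamma}\|_1\ \ge\ \tfrac12\|H_\perp\|_*+2\lambda_0\|H_{\Omega\setminus\Gamma}\|_1,$$
where we used Lemma 7. If the right side is zero, Lemma 7 applied to $H_T$ gives $\|H_T\|_F^2=0$, so $H=0$. $\blacksquare$

## 5. Proof of Theorem 2

### 5.1 The algorithm

Consider pairs $Z=(X,S)$ of $n_1\times n_2$ matrices, with $S$ supported on $\Omega$. Put
$$\|Z\|_\circ^2=2\|X\|_F^2+\|S\|_F^2/p,\qquad\mathcal AZ=(X_\Omega+S)/\sqrt p,\qquad Z^\star=(L,S^\star).$$

A *feasible point* consists of such a pair, symmetric matrices $P,Q,R,R'$, and scalars $\omega_{ij},w_{ij}$ for $(i,j)\in\Omega$, subject to
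$$\begin{pmatrix}P&X\\X^\top&R\end{pmatrix}\succeq0,\qquad P\preceq I,\quad P_{ii}\le\nu_1,\quad\operatorname{tr}P\le r,$$
$$\begin{pmatrix}Q&X^\top\\X&R'\end{pmatrix}\succeq0,\qquad Q\preceq I,\quad Q_{jj}\le\nu_2,$$
$$\begin{pmatrix}\omega_{ij}&S_{ij}\\S_{ij}&w_{ij}\end{pmatrix}\succeq0,\qquad\omega_{ij}\le1,\quad\sum_j\omega_{ij}\le\alpha pn_2,\quad\sum_i\omega_{ij}\le\alpha pn_1 .$$
These constraints imply $R\succeq X^\top X$, $R'\succeq XX^\top$ and $w_{ij}\ge S_{ij}^2$. So the *defect*
$$\mathcal V=\operatorname{tr}(R-X^\top X)+\operatorname{tr}(R'-XX^\top)+\frac1p\sum_{\Omega}(w_{ij}-S_{ij}^2)$$
is a sum of nonnegative terms.

The pair $Z^\star$ extends to a feasible point of defect zero. Take $P=UU^\top$, $Q=VV^\top$, $R=L^\top L$, $R'=LL^\top$ and $w_{ij}=(S^\star_{ij})^2$, and let $\omega$ be the indicator of the support of $S^\star$.

Let $\beta=36K$ and $Z^0=0$. Given $Z^t$, let $Z^{t+1}$ come from a feasible point that minimizes
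$$\beta\,\|\mathcal AZ-M/\sqrt p\|_F^2+\mathcal V+\|Z-Z^t\|_\circ^2\tag{13}$$
to additive accuracy $\eta^2$. Stop at the first $t$ with $2^{-t}\sqrt{\beta/p}\,\|M\|_F\le\eta$, and output the $X$ component of $Z^t$.

The quadratic terms in $\mathcal V+\|Z-Z^t\|_\circ^2$ cancel, so this sum is affine. Thus (13) is convex and can be written as a semidefinite program.

Comparison with the origin bounds all variables at the optimum. A strictly feasible point is given by $X=S=0$, $P=I/(2n)$, $Q=I/(2n)$, $R=I$, $R'=I$, $\omega_{ij}=1/(2n)$ and $w_{ij}=1$. (If $\alpha p\min(n_1,n_2)<1$, then $S^\star=0$ and we fix $S,\omega,w$ to zero.) The ellipsoid method therefore performs each step in polynomial time.

### 5.2 The error is controlled by the residual and the defect

**Lemma 8.** For a feasible point, put $H=X-L$, $D=S-S^\star$ and
$$\mathcal E^2=\beta\|\mathcal A(Z-Z^\star)\|_F^2+\mathcal V .$$
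Then
$$\|Z-Z^\star\|_\circ^2\le\mathcal E^2/8,\qquad\|H\|_*\le3\sqrt r\,\mathcal E,\qquad\|D\|_1\le3p\sqrt{\alpha n_1n_2}\,\mathcal E .$$

*Proof.* Let $\Lambda=\|H\|_F^2+\mathcal V$.

*Step 1: two factorizations.* Conjugate the first matrix constraint by $\operatorname{diag}(\Pi_U,\Pi_V)$. The result is positive semidefinite, with off-diagonal block $X_\perp=H_\perp$. Writing it as a Gram matrix gives $(H_\perp)_{ij}=\langle x_i,y_j\rangle$, where
$$|x_i|=|P^{1/2}\Pi_Ue_i|\le\sqrt{P_{ii}}+|U_i|\le2\sqrt{\nu_1},\qquad\sum_i|x_i|^2\le r,$$
$$\sum_j|y_j|^2=\operatorname{tr}\big(\Pi_V(R-X^\top X)\Pi_V\big)+\|H\Pi_V\|_F^2\le\Lambda .$$
In the same way, the second constraint gives $(H_\perp)_{ij}=\langle x_i',y_j'\rangle$ with $|y_j'|\le2\sqrt{\nu_2}$ and $\sum_i|x_i'|^2\le\Lambda$.

*Step 2: applying the sampling inequality.* We claim that
$$\|H\|_F^2\le\frac Kp\big(\|H_\Omega\|_F^2+48\nu\Lambda\log n\big),\tag{14}$$
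and that, for every $\alpha'\ge0$ and every $\alpha'$-sparse set $\Gamma'$,
$$\|H_{\Gamma'}\|_F^2\le432\,\alpha'\mu r\,p\Lambda.\tag{15}$$
Both are trivial if $\Lambda=0$, so assume $\Lambda>0$.

Write $H=H_\perp+AV^\top+UB^\top$ with $A=HV$ and $B=\Pi_VH^\top U$. Then $\|A\|_F^2,\|B\|_F^2\le\Lambda$. Choose powers of two with $\sigma_k^2\in[q_k,4q_k)$, where
$$q_i=\nu_2\big(|A_i|^2+4|x_i'|^2+\Lambda/n\big),\qquad q_j=\nu_1\big(|B_j|^2+4|y_j|^2+\Lambda/n\big).$$
Then
$$\sum_i\sigma_i^2\le24\nu_2\Lambda,\qquad\sum_j\sigma_j^2\le24\nu_1\Lambda.$$
The ratio of any two weights is at most $5n$, so $\sigma$ is a weight system. The matrices
$$G^1_{ij}=\Big\langle\frac{x_i}{2\sqrt{\nu_1}},\frac{2\sqrt{\nu_1}\,y_j}{\sigma_j}\Big\rangle,\qquad 
G^2_{ij}=\Big\langle\frac{2\sqrt{\nu_2}\,x_i'}{\sigma_i},\frac{y_j'}{2\sqrt{\nu_2}}\Big\rangle$$
are unit Gram matrices, and $(H_\perp)_{ij}=\sigma_jG^1_{ij}=\sigma_iG^2_{ij}$. Hence $H$ is admissible with $\chi=0$, $a_i=\sqrt{\nu_2}A_i/\sigma_i$ and $b_j=\sqrt{\nu_1}B_j/\sigma_j$.

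Now (5) gives (14). Summing $H_{ij}^2\le9(\sigma_i^2+\sigma_j^2)$ over $\Gamma'$ gives (15).

*Step 3: separating $H$ from $D$.* Fix $0<\delta<1/2$, and let
$$\Gamma'=\operatorname{supp}S^\star\cup\{(i,j)\in\Omega:\omega_{ij}>\delta\}.$$
This set is $(2\alpha/\delta)$-sparse. On $\Omega\setminus\Gamma'$ we have $D_{ij}=S_{ij}$ and $S_{ij}^2\le\delta w_{ij}$, so $D_{ij}^2\le2\delta(w_{ij}-S_{ij}^2)$. Therefore
$$\|D_{\Omega\setminus\Gamma'}\|_F^2\le2\delta p\Lambda.$$

For real numbers, $a^2+b^2\le2(a+b)^2+3a^2$. Apply this to the pair $H_{ij},D_{ij}$, taking $a=H_{ij}$ on $\Gamma'$ and $a=D_{ij}$ on $\Omega\setminus\Gamma'$. With (15), this yields
$$\frac{\|H_\Omega\|_F^2+\|D\|_F^2}p\le2\|\mathcal A(Z-Z^\star)\|_F^2+\Big(\frac{2592\,\alpha\mu r}\delta+6\delta\Big)\Lambda .$$
Combining with (14) and (1),
$$\|Z-Z^\star\|_\circ^2\le4K\|\mathcal A(Z-Z^\star)\|_F^2+2K\Big(\frac{2592\,c_0}\delta+6\delta+\frac{48}{C_0}\Big)\Lambda .$$
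Choose $\delta$, then $c_0$, then $C_0$, so that the coefficient of $\Lambda$ is at most $1/9$. Since $\Lambda\le\|Z-Z^\star\|_\circ^2+\mathcal V$, rearranging proves the first assertion. In particular,
$$\Lambda\le\|Z-Z^\star\|_\circ^2+\mathcal V\le\tfrac98\mathcal E^2.\tag{16}$$

*Step 4: the other two norms.* Step 1 gives $\|H_\perp\|_*\le\sqrt{r\Lambda}$. Also $H_T$ has rank at most $2r$. Hence
$$\|H\|_*\le(1+\sqrt2)\sqrt{r\Lambda}\le3\sqrt r\,\mathcal E.$$

Both $|\operatorname{supp}S^\star|$ and $\sum\omega_{ij}$ are at most $\alpha pn_1n_2$. Off the support of $S^\star$ we have $|D_{ij}|\le\sqrt{\omega_{ij}w_{ij}}$, and the $w_{ij}$ there sum to at most $p\mathcal V+\|D\|_F^2$. Applying Cauchy–Schwarz on and off that support, and then (16),
$$\|D\|_1\le2\sqrt{\alpha pn_1n_2}\,\sqrt{p\mathcal V+\|D\|_F^2}\le3p\sqrt{\alpha n_1n_2}\,\mathcal E.\qquad\blacksquare$$

### 5.3 Convergence

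Put $e=(E+F)/\sqrt p$, so that $M/\sqrt p=\mathcal AZ^\star+e$. By Lemma 8, every feasible point satisfies
$$|\langle e,\mathcal A(Z-Z^\star)\rangle|\le\frac{\|E\|_F}{\sqrt{p\beta}}\,\mathcal E+\frac{\|F\|\|H\|_*+\|F\|_\infty\|D\|_1}p\le3\varepsilon\,\mathcal E.\tag{17}$$
Let $\xi=6\beta\varepsilon$.

Compare the value of (13) at the new iterate with its value at $Z^\star$. Cancel $\beta\|e\|_F^2$, drop the nonnegative term $\|Z^{t+1}-Z^t\|_\circ^2$, and use (17). For the new iterate this gives
$$\mathcal E^2\le\xi\,\mathcal E+\|Z^t-Z^\star\|_\circ^2+\eta^2 .$$
Hence $\mathcal E^2\le\xi^2+2\|Z^t-Z^\star\|_\circ^2+2\eta^2$. By Lemma 8,
$$\|Z^{t+1}-Z^\star\|_\circ^2\le\tfrac14\|Z^t-Z^\star\|_\circ^2+\tfrac18\xi^2+\tfrac14\eta^2 .$$
Iterating,
$$\|Z^t-Z^\star\|_\circ\le2^{-t}\|Z^\star\|_\circ+\xi+\eta.$$

It remains to bound $\|Z^\star\|_\circ$. The origin is feasible with defect zero, and there (17) gives
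$$\mathcal E^2=\beta\langle M/\sqrt p-e,\mathcal AZ^\star\rangle\le\big(\sqrt{\beta/p}\,\|M\|_F+\xi\big)\mathcal E .$$
So $\|Z^\star\|_\circ\le\sqrt{\beta/p}\,\|M\|_F+\xi$ by Lemma 8. At termination,
$$\|\hat X-L\|_F\le2\xi+2\eta=12\beta\varepsilon+2\eta.$$
This proves Theorem 2. $\blacksquare$

## 6. The corollary and optimality

### Proof of Corollary 3

**(a)** Take $\alpha=c_0/(\mu r)$ and $C_0\ge12/c_0$. Then every set of at most $12\log n$ positions is $\alpha$-sparse. We may assume $\Delta>0$.

Call a position *large* if $N_{ij}^2>p\Delta^2/\log n$. There are at most $(\log n)/p$ large positions. Let $S^\star$ be the restriction of $N_\Omega$ to them, and put $E=N_\Omega-S^\star$ and $F=0$.

Each of
$$|\operatorname{supp}S^\star|\qquad\text{and}\qquad\frac{\|E\|_F^2\log n}{p\Delta^2}$$
is a sum of independent $[0,1]$-valued variables with mean at most $\log n$. Such a sum has exponential moment at most $n^2$, so it exceeds $12\log n$ with probability at most $n^{-10}$. Outside these two events, the support of $S^\star$ is $\alpha$-sparse and $\|E\|_F/\sqrt p\le\sqrt{12}\,\Delta$. Apply Theorem 2.

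**(b)** Take $\alpha=0$, $S^\star=E=0$ and $F=N_\Omega$. By the Chernoff bound, with probability at least $1-n^{-10}$ every line contains at most $2pn$ sampled positions.

We use the following case of the tail bound of Bandeira and van Handel [25]. If a matrix has independent standard Gaussian entries on a fixed set with at most $m$ positions per line, and zeros elsewhere, then its spectral norm exceeds $3\sqrt m+x$ with probability at most $n\exp(-x^2/C)$.

Conditioning on $\Omega$ gives $\|F\|\le Cs\sqrt{pn}$ with probability at least $1-n^{-10}$. Apply Theorem 2. $\blacksquare$

### Optimality

The following standard examples show that the orders cannot be improved. Suppose $1/\nu_1$ and $1/\nu_2$ are integers. Let $L$ consist of $r$ all-ones blocks of size $\nu_1^{-1}\times\nu_2^{-1}$, on disjoint rows and columns. This matrix is $\mu$-incoherent, and it remains so if we change the sign of a line or of a block.

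**Sample size.** Changing the sign of a suitable line changes only $1/\nu$ entries. All of them are missed with probability $(1-p)^{1/\nu}$. Any estimator therefore fails on one of the two matrices with at least half this probability. Failure probability $n^{-10}$ thus requires $p\ge c\min(1,\nu\log n)$, as in [2, 5].

**Outlier fraction.** Suppose $p\ge C_0\nu\log n$. By the Chernoff bound, with high probability the sampled positions in one block number at most $2p/\nu_2$ per row and $2p/\nu_1$ per column. They then form a $2/(\mu r)$-sparse set. With $\alpha=2/(\mu r)$, the adversary can erase the sign of that block, and no method can recover it.

**Noise.** Let $L'=(1+\Delta/\|L\|_F)L$. The matrix $L$ with noise $L'-L$ gives the same data as $L'$ with no noise. Every estimate is at distance at least $\Delta/2$ from one of them.

## References

1. C. Qiu, N. Vaswani. Recursive sparse recovery in large but structured noise – Part 2. arXiv:1303.1144.
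2. E. Candès, T. Tao. The power of convex relaxation: near-optimal matrix completion. *IEEE Trans. Inf. Theory*, 2010.
3. L. Ding, Y. Chen. Leave-one-out approach for matrix completion: primal and dual analysis. arXiv:1803.07554.
4. E. Hariri. Optimal matrix completion. arXiv:2611.40571.
5. H. Yan, Y. Cao, Y. Tong, Q. Zhang, C. Lu, X. Hu, B. Zhou. Achieving order-optimal matrix completion via nuclear norm minimization. arXiv:2612.05894.
6. E. Candès, X. Li, Y. Ma, J. Wright. Robust principal component analysis? *J. ACM*, 2011.
7. V. Chandrasekaran, S. Sanghavi, P. Parrilo, A. Willsky. Rank-sparsity incoherence for matrix decomposition. *SIAM J. Optim.*, 2011.
8. D. Hsu, S. Kakade, T. Zhang. Robust matrix decomposition with outliers. arXiv:1011.1518.
9. X. Yi, D. Park, Y. Chen, C. Caramanis. Fast algorithms for robust PCA via gradient descent. *NeurIPS*, 2016.
10. Y. Cherapanamjeri, K. Gupta, P. Jain. Nearly-optimal robust matrix completion. arXiv:1606.07315.
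11. Y. Chen, J. Fan, C. Ma, Y. Yan. Bridging convex and nonconvex optimization in robust PCA: noise, outliers, and missing data. arXiv:2001.05484.
12. T. Wang, K. Wei. Leave-one-out analysis for nonconvex robust matrix completion with general thresholding functions. arXiv:2407.19446.
13. Y. Chen, A. Jalali, S. Sanghavi, C. Caramanis. Low-rank matrix recovery from errors and erasures. *IEEE Trans. Inf. Theory*, 2013.
14. X. Li. Compressed sensing and matrix completion with constant proportion of corruptions. *Constr. Approx.*, 2013.
15. E. Candès, Y. Plan. Matrix completion with noise. arXiv:0903.3131.
16. F. Krahmer, D. Stöger. On the convex geometry of blind deconvolution and matrix completion. arXiv:1902.11156.
17. J. Kelner, J. Li, A. Liu, A. Sidford, K. Tian. Matrix completion in almost-verification time. arXiv:2308.03661.
18. Y. Chen, Y. Chi, J. Fan, C. Ma, Y. Yan. Noisy matrix completion: understanding statistical guarantees for convex relaxation via nonconvex optimization. *SIAM J. Optim.*, 2020.
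19. W. Burstein, A. Iosevich, B. Krause. Fourier ratio and restricted isometry via entropic descent, arXiv:2609.22568; and A hierarchical online-compression approach to proportional subsets of bounded orthonormal systems, arXiv:2610.39025.
20. I. Haviv, O. Regev. The restricted isometry property of subsampled Fourier matrices. arXiv:1507.01768.
21. P. Christiano. Online local learning via semidefinite programming. *STOC*, 2014.
22. D. Gross. Recovering low-rank matrices from few coefficients in any basis. *IEEE Trans. Inf. Theory*, 2011.
23. Y. Chen. Incoherence-optimal matrix completion. *IEEE Trans. Inf. Theory*, 2015.
24. D. Bertsimas, R. Cory-Wright, J. Pauphilet. A new perspective on low-rank optimization. *Math. Program.*, 2023.
25. A. Bandeira, R. van Handel. Sharp nonasymptotic bounds on the norm of random matrices with independent entries. *Ann. Probab.*, 2016.
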